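\documentclass{amsart}
\usepackage{amssymb,enumitem}

\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{prob*}{Problem}
\newtheorem*{ques*}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bs}{\boldsymbol{\Sigma}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Flow}{\mathrm{Flow}}
\newcommand{\Root}{\mathrm{Root}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cat}{{}^\frown}

\title[Complexity of the root and flow problems]{Descriptive complexity of the sets of measure-preserving transformations that have roots or embed in flows}
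\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study two problems going back to Halmos: which measure-preserving transformations have a square root, and which are time-one maps of flows? We show that neither has a Borel answer, since both sets are complete analytic. In fact, no Borel set separates the transformations that embed in a flow from those that have no roots at all. This remains true for rank one transformations, whose isomorphism relation is Borel, and even for rank one area-preserving $C^\infty$ diffeomorphisms of the two-torus. It is also true for mixing transformations of any prescribed entropy. For ergodic transformations with discrete spectrum the existence of roots is a Borel condition, but we show that embeddability in a flow is complete analytic there as well.
\end{abstract}

\maketitle

\section{Introduction}

The invertible measure-preserving transformations of a standard probability space form a Polish group. Many of their familiar properties, such as ergodicity, mixing, or having a given entropy, can be verified by countably many measurements and passages to the limit. Such properties define Borel subsets of the group. Other properties assert that some auxiliary transformation exists, and the sets they define are at first sight only analytic. To characterize a property of the second kind one looks for an equivalent condition of the first kind. If the set in question is complete analytic, then it is not Borel and there is no such condition.

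Here we consider two of the oldest properties of the second kind.

\begin{prob*}
Which invertible measure-preserving transformations $T$ can be written as $T=Q^2$, or more generally as $T=Q^p$ with $p\ge2$? Which can be written as $T=S_1$ for a measure-preserving flow $(S_t)_{t\in\R}$?
\end{prob*}

Halmos \cite{Hal42} proved in 1942 that an ergodic transformation with discrete spectrum has a square root if and only if $-1$ is not an eigenvalue. He returned to roots and flows in the problems of \cite{Hal56}. Chacon \cite{Chacon} and Ornstein \cite{OrnRoot} then constructed, respectively, weakly mixing and mixing transformations without roots. In the other direction, Ornstein \cite{OrnFlow} embedded Bernoulli shifts in flows, King \cite{King00} showed that a generic transformation has roots of all orders, and de la Rue and de Sam Lazaro \cite{RS} showed that it embeds in a flow. See \cite{KP} for more of this history. No general criterion has emerged, and Halmos's question of which transformations are squares appears as Problem~43, contributed by Thornton, in the recent list \cite{Open}.

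The closest results on complexity are those of Foreman, Rudolph and Weiss \cite{FRW}. They proved that isomorphism of ergodic transformations is complete analytic, and so is the property of commuting with a transformation other than a power. They also proved that isomorphism becomes Borel on the generic class of rank one transformations. Their first result was extended to diffeomorphisms of the torus by Foreman and Weiss \cite{FW22} and to $K$-automorphisms by Gerber and Kunde \cite{GK}. For continuous maps of an interval, Humke and Laczkovich \cite{HL} showed that the set of iterates is not Borel.

We answer both parts of the Problem negatively, with one construction. To each tree on $\omega$ we assign, continuously, a transformation that embeds in a flow if the tree has an infinite branch and has no root of any order otherwise. Hence every set lying between the time-one maps and the transformations with a root is $\bs^1_1$-hard. The transformations can be taken to be rank one area-preserving $C^\infty$ diffeomorphisms of $\T^2$ (Theorem~\ref{thm:main}). Thus the Problem has no Borel solution even on a class where the isomorphism problem has one. They can also be taken to be mixing, with any prescribed entropy (Theorem~\ref{thm:mixing}).

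Our rank one examples are compact abelian group extensions of rotations. Halmos's theorem shows that rotations alone would not do for square roots. For flows they do: embeddability is complete analytic among transformations with discrete spectrum that have roots of all orders (Theorem~\ref{thm:discrete}).

The mechanism is the following. Translation by a vector $a$ on a torus is the time-one map of the linear flow with velocity $a-m$, for any integer vector $m$. Its $p$-th roots among translations are given by the vectors $(a-m)/p$. We extend the translation by countably many cocycles, each attached to a sequence of linear equations in $m$. The flow lifts to the extension if $m$ solves almost all equations of each sequence. A root can lift only if $m$ does the same modulo $p$. Systems of equations of this kind can express that a tree has a branch.

\subsection*{Organization of the paper}
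We fix notation and recall the results we use in \S\ref{sec:voc}. In \S\ref{sec:ub} we define our sets and check that they are analytic. In \S\ref{sec:aux} we describe the equations and prove three approximation lemmas. The main construction is in \S\ref{sec:main}. In \S\ref{sec:mixing} we transfer it to mixing transformations by means of Poisson suspensions. Discrete spectrum is treated in \S\ref{sec:ds}, which is independent of \S\S\ref{sec:aux}--\ref{sec:mixing}.

\section{Definitions and notation}\label{sec:voc}

\subsection{General}
We write $\omega=\{0,1,\dots\}$, $\T=\R/\Z$ and $e(t)=\exp(2\pi it)$. The distance from a number $t$ to $\Z$ is $\|t\|$. Tori carry Haar measure, and finite-dimensional tori carry the maximum metric. An integer vector is \emph{primitive} if its coordinates have greatest common divisor $1$. A \emph{form} is an integer linear combination of finitely many coordinates. We evaluate forms both on real vectors and on points of tori. ``Almost all'' terms of a sequence means all but finitely many.

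\subsection{Analytic sets and trees}
A subset $A$ of a Polish space is \emph{analytic}, or $\bs^1_1$, if it is a continuous image of a Borel set. It is \emph{$\bs^1_1$-hard} if every analytic subset of $\omega^\omega$ is the preimage of $A$ under a continuous map. It is \emph{complete analytic} if it is both analytic and $\bs^1_1$-hard. A $\bs^1_1$-hard set is not Borel.

A \emph{tree} is a nonempty set $\cT\subseteq\omega^{<\omega}$ closed under initial segments. Trees form a closed subspace $\Tr$ of $2^{\omega^{<\omega}}$. A tree is \emph{illfounded} if it has an infinite branch, and \emph{wellfounded} otherwise. The illfounded trees form a complete analytic set \cite[27.1]{Kechris}.

\subsection{Transformations and flows}
Let $\Aut$ be the group of invertible measure-preserving transformations of a nonatomic standard probability space, modulo null sets. It is a Polish group in the weak topology, which is the strong operator topology on the Koopman operators $\varphi\mapsto\varphi\circ T$. We use measure space isomorphisms to identify the groups attached to different spaces. A \emph{flow} is a continuous homomorphism $t\mapsto S_t$ from $\R$ to $\Aut$. Up to null sets, this is the same as a measurable measure-preserving action of $\R$.

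Let $\Diff$ be the Polish group of area-preserving $C^\infty$ diffeomorphisms of $\T^2$, with the $C^\infty$ topology. Its inclusion in $\Aut$ is continuous. We fix complete compatible metrics $\rho$ on $\Aut$ and $\rho_\infty$ on $\Diff$, and put $R_t(x,y)=(x+t,y)$ on $\T^2$. Roots and flows are always taken in $\Aut$, also when $T$ is smooth.

A \emph{tower} for $T$ is a family of disjoint sets $B,TB,\dots,T^{q-1}B$, called its levels. We say that $T$ has \emph{rank one} if there is a sequence of towers such that every measurable set is the limit in measure of unions of levels of these towers; see \cite{Ferenczi} for equivalent definitions. Rank one transformations are ergodic. We will use King's weak closure theorem.

\begin{fact}[\cite{King86}]\label{fact:king}
If $T$ has rank one and $Q\in\Aut$ commutes with $T$, then $T^{n_i}\to Q$ for some sequence of integers $(n_i)$.
\end{fact}

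\subsection{Poisson suspensions}\label{sec:poisson}
Let $(X,\mu)$ be a nonatomic standard $\sigma$-finite measure space of infinite measure, and let $\cH=L^2(\mu)$. The Poisson process with intensity $\mu$ defines a nonatomic standard probability space $(X^*,\mu^*)$ of point configurations. An automorphism $S$ of $(X,\mu)$ moves configurations, and so defines an automorphism $S_*$ of $(X^*,\mu^*)$. The map $S\mapsto S_*$ is a homomorphism. We need two standard facts \cite{LP,Roy}.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} The space $L^2(\mu^*)$ is canonically the sum $\bigoplus_{d\ge0}\cH^{\odot d}$ of the symmetric tensor powers $\cH^{\odot d}\subseteq\cH^{\otimes d}$. If $W$ is the Koopman operator of $S$, then that of $S_*$ acts on the $d$-th summand as $W^{\otimes d}$.
\item\label{P2} The summand with $d=0$ consists of the constants. The summand with $d=1$ consists of the compensated Poisson integrals $I(\varphi)$, $\varphi\in\cH$. The variable $I(\varphi)$ is real if and only if $\varphi$ is. In that case its law is infinitely divisible, and its L\'evy measure is the restriction of $\mu\circ\varphi^{-1}$ to $\R\setminus\{0\}$.
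\end{enumerate}

\section{Upper bounds}\label{sec:ub}

\begin{defn}
For $p\ge2$ let $\Root_p=\{Q^p:Q\in\Aut\}$. Put
\[
\Root=\bigcup_{p\ge2}\Root_p,\qquad \Root_\infty=\bigcap_{p\ge2}\Root_p,\qquad
\Flow=\{S_1:(S_t)\text{ is a flow}\}.
\]
\end{defn}

Clearly $\Flow\subseteq\Root_\infty\subseteq\Root_p\subseteq\Root$.

\begin{fact}\label{fact:ub}
The sets $\Flow$, $\Root_\infty$, $\Root_p$ and $\Root$ are analytic.
\end{fact}

\begin{proof}
The map $Q\mapsto Q^p$ is continuous, and analytic sets are closed under countable unions and intersections. Flows form a closed subset of the Polish space $C(\R,\Aut)$, and evaluation at $1$ is continuous.
\end{proof}

The classes of rank one transformations, of mixing transformations with a given entropy, and of ergodic transformations with discrete spectrum are Borel (see \cite{Foreman,FRW}). So our sets remain analytic when intersected with any of these classes. Their preimages in $\Diff$ are analytic too.

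\section{Auxiliary results}\label{sec:aux}

We begin with the equations. Their unknowns are $m_s$ for $s\in\omega^{<\omega}$. They are arranged in \emph{families} indexed by $J=\{*\}\cup(\omega^{<\omega}\times\{+,-\})$, and each family is a sequence indexed by $N\in\omega$. The $N$-th equation is
\begin{align*}
m_\emptyset&=1&&\text{in the family }*,\\
m_s-\sum_{i<N}m_{s\cat i}&=0&&\text{in the family }(s,+),\\
m_s&=0&&\text{in the family }(s,-).
\end{align*}
Thus families of the first and third kinds repeat one equation infinitely often. Given a tree $\cT$, we call a family \emph{active} unless it is $(s,-)$ with $s\in\cT$. We put $\eps_j=1$ if $j$ is active and $\eps_j=0$ otherwise. Each $\eps_j$ is a continuous function of $\cT$.

\begin{lem}\label{lem:eq}
For a tree $\cT$ and $p\ge2$ the following are equivalent.
\begin{enumerate}
\item $\cT$ is illfounded.
\item Some integer vector $m$ satisfies almost all equations of each active family.
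\item Some integer vector $m$ satisfies modulo $p$ almost all equations of each active family.
\end{enumerate}
\end{lem}

\begin{proof}
The indicator function of the set of initial segments of a branch is as in (2), and (2) implies (3). Assume (3). Modulo $p$, we have $m_\emptyset\not\equiv0$, and $m_s\not\equiv0$ implies both that $s\in\cT$ and that $m_{s\cat i}\not\equiv0$ for some $i$. This gives a branch.
\end{proof}

\begin{lem}\label{lem:circle}
Let $1\le d<d'$, let $u\in\Z^d$ be primitive, and let $q\ge1$ and $\eta>0$. Let $\ell$ be a nonzero form on $\R^{d'}$. Then there is a primitive $v\in\Z^{d'}$ with positive coordinates such that $v\equiv(u,0,\dots,0)\pmod q$, $\ell(v)\ne0$, and the image of $\R v$ is $\eta$-dense in $\T^{d'}$.
\end{lem}

\begin{proof}
Put $u_i=0$ for $i>d$. Choose $\gamma_i\in(0,1/(2q))$ for $i<d'$ so that the coordinates of $\gamma=(\gamma_1,\dots,\gamma_{d'-1},1)$ are rationally independent. For a prime $P$ let
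\[
v_i=u_i+q\lfloor P\gamma_i\rfloor\quad(i<d'),\qquad v_{d'}=qP.
\]
Then $v/(qP)\to\gamma$ as $P\to\infty$. We have $\ell(\gamma)\neq0$, and a compact segment of $\R\gamma$ has $\eta/2$-dense image in the torus. So for large $P$ the image of $\R v$ is $\eta$-dense, $\ell(v)\ne0$, and $0<v_i<P$ for $i<d'$. A prime dividing all coordinates of $v$ would be less than $P$. It would then divide $q$, and hence all the $u_i$, which is impossible.
\end{proof}

\begin{lem}\label{lem:tower}
Suppose that a tower $B,\dots,S^{q-1}B$ for $S\in\Aut$ covers the space, and let $\eta>0$. Then every $T$ close enough to $S$ has a tower $B',\dots,T^{q-1}B'$ of total measure at least $1-\eta$ with $T^iB'\subseteq S^iB$ for $0\le i<q$.
\end{lem}

\begin{proof}
Take $B'=\bigcap_{i<q}T^{-i}S^iB$. Its measure tends to $1/q$ as $T\to S$.
\end{proof}

The last lemma is a version of a standard step in the method of Anosov and Katok \cite{AK}. We use the known fact that compactly supported area-preserving $C^\infty$ diffeomorphisms of an open rectangle are weakly dense among its measure-preserving automorphisms. (Permutations of fine grids of rectangles are weakly dense \cite{Hal56}, and they can be approximated by such diffeomorphisms \cite{AK,FW19}.)

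\begin{lem}\label{lem:smooth}
If $h\in\Aut$ commutes with $R_{1/q}$, then $h$ is a weak limit of elements of $\Diff$ commuting with $R_{1/q}$.
\end{lem}

\begin{proof}
These weak limits form a closed group $\Gamma$. Each automorphism of the rectangle $(0,1/q)\times(0,1)$ extends uniquely to an automorphism of $\T^2$ commuting with $R_{1/q}$. By the fact just quoted, all these extensions lie in $\Gamma$. Composing $h$ with one of them, we may assume that $h$ fixes each orbit of $R_{1/q}$ as a set. Then $h(z)=R_{c(z)/q}(z)$ for an $R_{1/q}$-invariant function $c$ with values in $\{0,\dots,q-1\}$. Conjugating by another such extension, we may assume that the level sets of $c$ are horizontal strips. Now $h$ is a weak limit of smooth shears $(x,y)\mapsto(x+\psi(y),y)$, so $h\in\Gamma$.
\end{proof}

\section{Main results}\label{sec:main}

In this section we construct, for each tree, a skew product on an infinite-dimensional torus together with a smooth model of it on $\T^2$. Both are limits of conjugates of rational translations, as in \cite{AK}. The cocycles are convergent sums of coboundaries whose transfer functions diverge, a device familiar from \cite{Furstenberg}. Lemma~\ref{lem:construction} carries out the construction, and Lemmas~\ref{lem:flow} and~\ref{lem:root} relate flows and roots to the equations of \S\ref{sec:aux}.

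Enumerate the pairs $(j,N)\in J\times\omega$ by the integers $n\ge1$, beginning with $(*,0)$. Write the $n$-th equation as
\[
\ell_n(m)=b_n,
\]
and let $j(n)$ be its family. Here $\ell_n$ is a nonzero form and $b_n\in\{0,1\}$. Take new symbols $o,w_1,w_2,\dots$ and put
\[
\Lambda_{\rm b}=\omega^{<\omega}\sqcup\{w_1,w_2,\dots\},\qquad
\Lambda_{\rm f}=J\sqcup\{o\},\qquad
\Lambda=\Lambda_{\rm b}\sqcup\Lambda_{\rm f},\qquad Y=\T^\Lambda.
\]
We call the coordinates in $\Lambda_{\rm b}$ and $\Lambda_{\rm f}$ the \emph{base} and \emph{fibre} coordinates. Let $\nu$ be Haar measure on $Y$, and let $\zeta_1,\zeta_2,\dots$ list the characters of $Y$.

Given positive integers $k_1,k_2,\dots$, define forms in the base coordinates by
\[
\theta_n(y)=\ell_n(y)-k_n\,y_{w_n}.
\]
For a tree $\cT$ we attach a set of forms to each fibre coordinate. We put $\cX_o=\{y_{w_n}:n\ge1\}$. For $j\in J$ we put $\cX_j=\{\theta_n:j(n)=j\}$ if $j$ is active, and $\cX_j=\emptyset$ otherwise. Each $\cX_j$ is linearly independent, since $y_{w_n}$ occurs in $\theta_n$ and in no other $\theta_{n'}$. Hence its members are independent uniformly distributed $\T$-valued random variables on $(Y,\nu)$.

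Let $\sigma(t)=(2\pi)^{-1}\cos2\pi t$, a $1$-Lipschitz function on $\T$. Call $\xi\in\R^\Lambda$ \emph{admissible} for $\cT$ if $\sum_{\chi\in\cX_j}\|\chi(\xi)\|<\infty$ for each $j\in\Lambda_{\rm f}$. For admissible $\xi$ define $\Psi_\cT(\xi)\colon Y\to Y$ by
\begin{equation}\label{eq:Psi}
\begin{aligned}
y_\lambda&\mapsto y_\lambda+\xi_\lambda&&(\lambda\in\Lambda_{\rm b}),\\
y_j&\mapsto y_j+\xi_j+\sum_{\chi\in\cX_j}\bigl(\sigma(\chi(y)+\chi(\xi))-\sigma(\chi(y))\bigr)&&(j\in\Lambda_{\rm f}).
\end{aligned}
\end{equation}
Each series converges uniformly and depends only on the base coordinates, so $\Psi_\cT(\xi)$ is a $\nu$-preserving homeomorphism. Admissible vectors form a group, and $\Psi_\cT$ is a homomorphism from this group to $\Aut$ which is trivial on $\Z^\Lambda$.

\begin{lem}\label{lem:construction}
There are positive integers $k_n$, an increasing sequence of positive integers $q_n$, and a vector $a\in\R^\Lambda$, none depending on the tree, such that
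\begin{equation}\label{eq:small}
|a_{w_n}|\le2^{1-n}\quad\text{and}\quad|\theta_n(a)-b_n|\le2^{-n}\qquad(n\ge1),
\end{equation}
and the transformations $D_\cT=\Psi_\cT(a)$ have the following properties.
\begin{enumerate}
\item\label{it:rank} $D_\cT$ has rank one.
\item\label{it:rigid} $\|\zeta_i\circ D_\cT^{q_n}-\zeta_i\|_2\le2^{-n}$ whenever $i\le n$.
\item\label{it:smooth} $D_\cT$ is isomorphic to some $f_\cT\in\Diff$, and both $\cT\mapsto D_\cT\in\Aut$ and $\cT\mapsto f_\cT\in\Diff$ are continuous.
\end{enumerate}
\end{lem}

\begin{proof}
Fix finite sets $\{\emptyset\}=\Lambda_0\subset\Lambda_1\subset\cdots$ with union $\Lambda$. For $n\ge1$ we require that $\Lambda_n$ contain $o$, $j(n)$ and the variables of $\ell_{n+1}$, and that $w_i\in\Lambda_n$ exactly when $i\le n$. We regard $\R^{\Lambda_n}$ as a subspace of $\R^\Lambda$. Let $L_\xi$ denote the translation of $Y$ by $\xi\in\R^\Lambda$.

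If $v\in\Z^{\Lambda_n}$ is primitive, then an automorphism of $\T^{\Lambda_n}$ takes the circle $\{tv\}$ to a coordinate circle. The other coordinates of $Y$ form a nonatomic standard probability space. So the circle action $(L_{tv})$ on $Y$ is isomorphic to the action $(R_t)$ on $\T^2$. Let $v_0=1\in\Z^{\Lambda_0}$, and identify $Y$ with $\T^2$ as a measure space so that $L_{tv_0}=R_t$.

For a form $\chi$ in the base coordinates and $j\in\Lambda_{\rm f}$, let $g(\chi,j)$ be the homeomorphism of $Y$ which adds $\sigma(\chi(y))$ to $y_j$ and changes nothing else. These maps preserve $\nu$ and commute with each other, and
\begin{equation}\label{eq:commute}
g(\chi,j)\text{ commutes with }L_\xi\text{ whenever }\chi(\xi)\in\Z.
\end{equation}
Put $G_0=H_0=\id$ and
\[
G_n=H_{n-1}\,g(y_{w_n},o),\qquad H_n=G_n\,g(\theta_n,j(n))^{\eps_{j(n)}}.
\]
The map $G_n$ is known once $k_1,\dots,k_{n-1}$ are. It involves only the coordinates in $\Lambda_n$, so it is also a homeomorphism of $\T^{\Lambda_n}$.

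At stage $n$ we choose $k_n$, a primitive $v_n\in\Z^{\Lambda_n}$, a vector $a_n\in\Q^{\Lambda_n}$, a rational $\alpha_n$ with denominator $q_n$ in lowest terms, and $\delta_n>0$. These do not depend on $\cT$. We also choose $K_n\in\Diff$ and $\Phi_n\in\Aut$. Like $G_n$ and $H_n$, they depend on $\cT$ only through $\eps_{j(1)},\dots,\eps_{j(n)}$. There are thus finitely many cases at each stage, and every requirement below is imposed in all of them. Writing
\[
C^n_t=G_nL_{tv_n}G_n^{-1},\qquad D_n=H_nL_{a_n}H_n^{-1},\qquad f_n=K_nR_{\alpha_n}K_n^{-1},
\]
we maintain the conditions
\begin{gather}
a_n\equiv\alpha_nv_n\pmod{\Z^\Lambda},\qquad \ell_{n+1}(a_n)\ne b_{n+1},\label{eq:I1}\\
D_n=C^n_{\alpha_n},\qquad C^n_t=\Phi_nK_nR_tK_n^{-1}\Phi_n^{-1}\quad(t\in\R).\label{eq:I2}
\end{gather}
They hold for $n=0$ with $a_0=0$, $\alpha_0=0$ and $K_0=\Phi_0=\id$, since $b_1=1$. Let $\delta_0=1/2$. Stage $n\ge1$ has four steps.

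\smallskip
\emph{Step 1: the circle.} Choose $\eta>0$ so that $G_n$ maps subsets of $\T^{\Lambda_n}$ of diameter at most $4\eta$ to sets of diameter at most $1/n$. Let $v_n$ be given by Lemma~\ref{lem:circle} for $v_{n-1}$, $q_{n-1}$, $\eta$ and $\ell_{n+1}$. Then $\alpha_{n-1}v_n\equiv a_{n-1}\pmod{\Z^\Lambda}$. The $w_n$-coordinate of $a_{n-1}$ is zero, so \eqref{eq:commute} gives
\begin{equation}\label{eq:same}
C^n_{\alpha_{n-1}}=D_{n-1}=C^{n-1}_{\alpha_{n-1}}.
\end{equation}

\smallskip
\emph{Step 2: the smooth conjugacy.} Choose $\Theta\in\Aut$ with $C^n_t=\Theta R_t\Theta^{-1}$ for all $t$. By \eqref{eq:I2} and \eqref{eq:same}, the map $h=K_{n-1}^{-1}\Phi_{n-1}^{-1}\Theta$ commutes with $R_{\alpha_{n-1}}$, and so with $R_{1/q_{n-1}}$. Use Lemma~\ref{lem:smooth} to pick $\tilde h\in\Diff$ which commutes with $R_{1/q_{n-1}}$ and is close to $h$. Put
\[
K_n=K_{n-1}\tilde h,\qquad \Phi_n=\Theta K_n^{-1}=\Phi_{n-1}K_{n-1}h\tilde h^{-1}K_{n-1}^{-1}.
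\]
We take $\tilde h$ so close to $h$ that $\rho(\Phi_n,\Phi_{n-1})<\delta_{n-1}$. The second part of \eqref{eq:I2} now holds, and
\begin{equation}\label{eq:samef}
K_nR_{\alpha_{n-1}}K_n^{-1}=f_{n-1}.
\end{equation}

\smallskip
\emph{Step 3: the perturbation.} For a large integer $k_n$ put
\[
\tau=\frac{\ell_n(a_{n-1})-b_n}{k_n(v_n)_{w_n}-\ell_n(v_n)},\qquad
a_n=a_{n-1}+\tau v_n,\qquad\alpha_n=\alpha_{n-1}+\tau.
\]
Then $a_n\equiv\alpha_nv_n$ and $\theta_n(a_n)=b_n$. By \eqref{eq:commute} it follows that $D_n=G_nL_{a_n}G_n^{-1}=C^n_{\alpha_n}$.

By \eqref{eq:I1} at stage $n-1$, the number $\tau$ is nonzero, and it tends to $0$ as $k_n\to\infty$. In particular $q_n\to\infty$ as $k_n\to\infty$. Since $\ell_{n+1}(v_n)\ne0$, at most one value of $\tau$ gives $\ell_{n+1}(a_n)=b_{n+1}$. The group generated by $a_n$ in $\T^{\Lambda_n}$ is the subgroup of order $q_n$ of the $\eta$-dense circle $\{tv_n\}$. So we can fix $k_n$ so large that \eqref{eq:I1} holds, $q_n>q_{n-1}$, and this group is $2\eta$-dense. By \eqref{eq:same} and \eqref{eq:samef} we can also ensure that
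\[
|a_n-a_{n-1}|_\infty<\delta_{n-1},\qquad\rho(D_n,D_{n-1})<\delta_{n-1},\qquad\rho_\infty(f_n,f_{n-1})<\delta_{n-1}.
\]
The group generated by $a_n$ has a Borel fundamental domain $F\subseteq\T^{\Lambda_n}$ inside the $2\eta$-ball about $0$. Let $B_n=G_n(F\times\T^{\Lambda\setminus\Lambda_n})$. The sets $D_n^iB_n$, $0\le i<q_n$, partition $Y$, and their projections to $\T^{\Lambda_n}$ have diameter at most $1/n$.

\smallskip
\emph{Step 4: the tolerance.} Choose $\delta_n\le\delta_{n-1}/2$ so small that the following hold whenever $|\xi-a_n|_\infty\le2\delta_n$ and $\rho(T,D_n)\le2\delta_n$:
\begin{enumerate}[label=(\alph*)]
\item $|\theta_n(\xi)-b_n|\le2^{-n}$ and $\rho(H_nL_\xi H_n^{-1},D_n)\le2^{-n}$;
\item $T$ has a tower of measure at least $1-1/n$, each level of which lies in one of the sets $D_n^iB_n$;
\item $\|\zeta_i\circ T^{q_n}-\zeta_i\|_2\le2^{-n}$ for $i\le n$.
\end{enumerate}
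This is possible by continuity, by Lemma~\ref{lem:tower}, and because $D_n^{q_n}=\id$. Stage $n$ is complete.

\smallskip
The sequences $a_n$, $D_n$, $f_n$ and $\Phi_n$ converge to limits $a$, $D_\cT$, $f_\cT$ and $\Phi_\cT$, and each limit is within $2\delta_n\le2^{-n}$ of the $n$-th term. By \eqref{eq:I2} we have $D_\cT=\Phi_\cT f_\cT\Phi_\cT^{-1}$. The maps $\cT\mapsto D_\cT$ and $\cT\mapsto f_\cT$ are uniform limits of locally constant maps. This proves \eqref{it:smooth}.

Conditions (a)--(c) apply to $\xi=a$ and $T=D_\cT$ for every $n$. Since $(a_{n-1})_{w_n}=0$, we get \eqref{eq:small}, so $a$ is admissible. The map $H_nL_aH_n^{-1}$ is given by \eqref{eq:Psi} with the series restricted to the forms $y_{w_i}$ and $\theta_i$ with $i\le n$. It therefore tends to $\Psi_\cT(a)$, and (a) gives $D_\cT=\Psi_\cT(a)$. Condition (c) is \eqref{it:rigid}.

Finally, by (b), each continuous function on $Y$ is an $L^2$ limit of linear combinations of indicators of the levels of the $n$-th tower. The same then holds for every function in $L^2(\nu)$, which gives \eqref{it:rank}.
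\end{proof}

From now on $D_\cT$ and $f_\cT$ are as in Lemma~\ref{lem:construction}.

\begin{lem}\label{lem:flow}
If $\cT$ is illfounded, then $D_\cT\in\Flow$.
\end{lem}

\begin{proof}
Let $m$ be as in Lemma~\ref{lem:eq}(2), extended by zeros to an element of $\Z^\Lambda$, and put $\xi=a-m$. Then $\xi_{w_n}=a_{w_n}$ for all $n$. If $j$ is active, then for almost all $n$ with $j(n)=j$ we have
\[
\theta_n(\xi)=\theta_n(a)-\ell_n(m)=\theta_n(a)-b_n.
\]
By \eqref{eq:small}, $\sum_{\chi\in\cX_j}|\chi(\xi)|<\infty$ for every $j\in\Lambda_{\rm f}$. Note that these are absolute values of real numbers. It follows that $t\xi$ is admissible for every real $t$, and that the series in \eqref{eq:Psi} for $t\xi$ converge uniformly for bounded $t$. So $t\mapsto\Psi_\cT(t\xi)$ is a flow. Its time-one map is $\Psi_\cT(a-m)=D_\cT$.
\end{proof}

\begin{lem}\label{lem:root}
If $D_\cT\in\Root$, then $\cT$ is illfounded.
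\end{lem}

\begin{proof}
Write $D=D_\cT$, and let $Q^p=D$ with $p\ge2$. By Fact~\ref{fact:king}, $Q=\lim_iD^{n_i}$ for some integers $n_i$. For $\lambda\in\Lambda_{\rm b}$ the functions $e(y_\lambda)\circ D^{n_i}=e(n_ia_\lambda)e(y_\lambda)$ converge in $L^2$. Hence there is $\beta\in\R^{\Lambda_{\rm b}}$ such that $n_ia_\lambda\to\beta_\lambda$ modulo $1$ for each $\lambda$, and $Q$ translates the base coordinates by $\beta$.

We claim that for each $j\in\Lambda_{\rm f}$ with $\cX_j\ne\emptyset$,
\begin{equation}\label{eq:null}
\|\chi(\beta)\|\to0\quad\text{as $\chi$ runs through }\cX_j.
\end{equation}
For $t\in\T$ put
\[
\kappa(t)=\Bigl|\int_\T e\bigl(\sigma(u+t)-\sigma(u)\bigr)\,du\Bigr|.
\]
This function is continuous and at most $1$. If $\kappa(t)=1$, then the continuous function $\sigma(u+t)-\sigma(u)$ is constant modulo $1$, hence constant, hence zero. This forces $t=0$. Now $D^{n_i}=\Psi_\cT(n_ia)$, and the members of $\cX_j$ are independent and uniformly distributed. So \eqref{eq:Psi} gives
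\[
\bigl|\langle e(y_j)\circ D^{n_i},\,e(y_j)\circ D^{n_{i'}}\rangle\bigr|
=\prod_{\chi\in\cX_j}\kappa\bigl(n_i\chi(a)-n_{i'}\chi(a)\bigr).
\]
The left side tends to $1$ as $i,i'\to\infty$, and it is a lower bound for every factor on the right. Therefore
\[
\sup_{\chi\in\cX_j}\|n_i\chi(a)-n_{i'}\chi(a)\|\to0\qquad(i,i'\to\infty).
\]
Thus $n_i\chi(a)\to\chi(\beta)$ modulo $1$, uniformly in $\chi\in\cX_j$. For fixed $i$ we have $\|n_i\chi(a)\|\to0$ along $\cX_j$, by \eqref{eq:small}. The claim follows.

Since $Q^p=D$, the numbers $m_\lambda=a_\lambda-p\beta_\lambda$, $\lambda\in\Lambda_{\rm b}$, are integers. By \eqref{eq:small} and \eqref{eq:null} for $j=o$, we have $\|m_{w_n}/p\|\to0$. So $p$ divides $m_{w_n}$ for almost all $n$. Next,
\[
\theta_n(\beta)=\frac{\theta_n(a)-b_n}{p}+\frac{b_n-\ell_n(m)+k_nm_{w_n}}{p},
\]
and the first term tends to $0$. If $j$ is active, then \eqref{eq:null} shows that $\ell_n(m)\equiv b_n\pmod p$ for almost all $n$ with $j(n)=j$. By Lemma~\ref{lem:eq}, the tree $\cT$ is illfounded.
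\end{proof}

\begin{thm}\label{thm:main}
There is a continuous map $\cT\mapsto f_\cT$ from $\Tr$ to the area-preserving $C^\infty$ diffeomorphisms of $\T^2$ such that every $f_\cT$ has rank one and:
\begin{enumerate}
\item if $\cT$ is illfounded, then $f_\cT$ is the time-one map of a measure-preserving flow;
\item if $\cT$ is wellfounded, then $f_\cT$ has no measure-preserving root of any order $p\ge2$.
\end{enumerate}
\end{thm}

\begin{proof}
Combine Lemmas~\ref{lem:construction}, \ref{lem:flow} and~\ref{lem:root}.
\end{proof}

\begin{cor}\label{cor:main}
Every set $A$ with $\Flow\subseteq A\subseteq\Root$ is $\bs^1_1$-hard. The sets $\Flow$, $\Root_\infty$, $\Root$ and $\Root_p$, for each $p\ge2$, are complete analytic. So are their intersections with the class of rank one transformations, both in $\Aut$ and in $\Diff$.
\end{cor}

\begin{proof}
In each case the preimage under $\cT\mapsto f_\cT$ is the set of illfounded trees. The upper bounds are in \S\ref{sec:ub}.
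\end{proof}

It also follows that roots cannot be extracted by a Borel rule, even when they are known to exist.

\begin{cor}
For $p\ge2$ there is no Borel map $F\colon\Aut\to\Aut$ such that $F(T)^p=T$ for every $T\in\Flow$.
\end{cor}

\begin{proof}
The Borel set $\{T:F(T)^p=T\}$ would lie between $\Flow$ and $\Root$.
\end{proof}

\section{Mixing and positive entropy}\label{sec:mixing}

The transformations $D_\cT$ have many eigenfunctions, and the proof of Lemma~\ref{lem:root} relies on them. One might hope for a Borel criterion under a mixing assumption. The next result rules this out.

\begin{thm}\label{thm:mixing}
For each $h\in[0,\infty]$ there is a continuous map $\cT\mapsto M_\cT$ from $\Tr$ to the mixing transformations of entropy $h$ such that $M_\cT\in\Flow$ if $\cT$ is illfounded, and $M_\cT\notin\Root$ if $\cT$ is wellfounded. Hence each of $\Flow$, $\Root_\infty$, $\Root_p$ and $\Root$ meets the class of mixing transformations of entropy $h$ in a complete analytic set.
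\end{thm}

We will take the Poisson suspension of $Z_1\times D_\cT$, where $(Z_t)$ is a fixed rank one flow preserving an infinite measure. Two known ideas are used. One is to tell tensor powers apart by the size of their correlations along a sequence of times, as in \cite{Stepin} and, for mixing systems, \cite{Ryzhikov}. The other is that an automorphism of a Poisson space which preserves the summand $\cH$ in \ref{P1} comes from the underlying space \cite{Roy}. We prove the forms of both that we need.

We first construct the flow. Divide the positive integers into consecutive blocks $I_2,I_3,\dots$ with $|I_r|=4^r$, and write $r(k)=r$ for $k\in I_r$. Let $t_r=1$ for even $r$ and $t_r=\sqrt2$ for odd $r$. Put $h_0=1$. Given $h_{k-1}$, choose $n(k)\ge r(k)$, larger than all earlier choices, so that
\[
\Delta_k:=q_{n(k)}-t_{r(k)}>2h_{k-1}.
\]
Choose a set $C_k$ of $r(k)$ real numbers whose two least elements are $1$ and $1+\Delta_k$. Let the other elements grow so fast that $0$ and the differences $c-c'$, over ordered pairs of distinct $c,c'\in C_k$, are at mutual distances greater than $2h_{k-1}$. Put $h_k=2(\max C_k+h_{k-1})$.

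Let $\Omega_k=[0,h_k)\times\prod_{i>k}C_i$. On the first factor we take Lebesgue measure divided by $r(1)\cdots r(k)$, and on the others the uniform probabilities. The map
\[
(x,c_k,c_{k+1},\dots)\mapsto(x+c_k,c_{k+1},\dots)
\]
is a measure-preserving embedding of $\Omega_{k-1}$ in $\Omega_k$. Let $\Omega$ be the increasing union. Its measure is infinite, since $h_k\ge2r(k)h_{k-1}$. Each embedding increases the distance from $x$ to both ends of the interval by at least $1$. So adding $t$ to $x$ in $\Omega_k$, for large $k$, defines a measure-preserving flow $(Z_t)$ on $\Omega$. This flow is ergodic. Indeed, an invariant set does not depend on $x$ within any $\Omega_k$, so it is determined by a tail event of the independent coordinates $c_i$.

Fix a tree $\cT$ and put $\cH=L^2(\Omega\times Y)$. Let $U_t$, $V_t$ and $W$ be the Koopman operators of $Z_t$, $Z_t\times\id$ and $Z_1\times D_\cT$, respectively.

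\begin{lem}\label{lem:spectral}
The operator $W$ has the following properties.
\begin{enumerate}
\item\label{s1} $W^n\to0$ weakly as $n\to\infty$.
\item\label{s2} If $d\ge2$ and $A\colon\cH\to\cH^{\otimes d}$ is a bounded operator with $AW=W^{\otimes d}A$, then $A=0$.
\item\label{s3} A bounded operator commuting with $W$ commutes with every $V_t$.
\item\label{s4} $W^{\otimes d}$ has singular spectrum for every $d\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
Say that $\varphi\in L^2(\Omega)$ has \emph{level} $l$ if it vanishes outside $\Omega_l$ and depends only on $x$ there. It then has every higher level, and such functions form a dense subspace. Let $\varphi$ be a unit vector of level $l$. For $k\ge l$ let $\varphi_k$ be the corresponding function on $[0,h_k)$, extended by zero, so that $\varphi_k(x)=\sum_{c\in C_k}\varphi_{k-1}(x-c)$ for $k>l$. Put
\[
\gamma(u)=\langle U_u\varphi,\varphi\rangle,\qquad
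\gamma_k(u)=\frac1{r(1)\cdots r(k)}\int_\R\varphi_k(x+u)\overline{\varphi_k(x)}\,dx.
\]
Then $|\gamma_k|\le1$, the function $\gamma_k$ vanishes outside $(-h_k,h_k)$, and $\gamma_k(u)=\gamma(u)$ once $k-l\ge|u|$. Moreover
\[
\gamma_k(u)=\gamma_{k-1}(u)+\frac1{r(k)}\sum_{c\ne c'\in C_k}\gamma_{k-1}(u-c+c'),
\]
and the terms on the right have disjoint supports. It follows that $\gamma=\gamma_k$ on $[-h_k,h_k]$, and that for $k>l$
\begin{align}
|\gamma(u)|&\le1/r(k)&&\text{if }h_{k-1}<|u|\le h_k,\label{eq:decay}\\
\gamma(u\pm\Delta_k)&=\gamma(u)/r(k)&&\text{if }|u|\le h_{k-1}.\label{eq:return}
\end{align}
By \eqref{eq:decay} and polarization, $U_u\to0$ weakly as $u\to\infty$. This gives \eqref{s1}.

Let $\psi$ be a tensor product of $d$ unit vectors of level $l$. By \eqref{eq:return}, for $k>k'>l$ we have
\[
\langle U_{\Delta_k}^{\otimes d}\psi,\psi\rangle=r(k)^{-d},\qquad
\langle U_{\Delta_k}^{\otimes d}\psi,U_{\Delta_{k'}}^{\otimes d}\psi\rangle=r(k)^{-d}r(k')^{-d}.
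\]
So the vectors $U_{\Delta_k}^{\otimes d}\psi-r(k)^{-d}\psi$, $k>l$, are pairwise orthogonal and have norm at most $1$. For large $r$, their average over $k\in I_r$ therefore has norm at most $2^{-r}$. Define
\[
P_r(z)=4^{-r}\sum_{k\in I_r}z^{q_{n(k)}},\qquad
N_{r,d}=P_r(W^{\otimes d})-r^{-d}V_{t_r}^{\otimes d}.
\]
Let $F=\psi\otimes\zeta\in\cH^{\otimes d}$, where $\zeta$ is a tensor product of $d$ characters of $Y$. We call such vectors \emph{elementary}. They span a dense subspace. For $k\in I_r$ we have $q_{n(k)}=\Delta_k+t_r$. For large $r$, Lemma~\ref{lem:construction}\eqref{it:rigid} shows that $D_\cT^{q_{n(k)}}$, acting in each factor, moves $\zeta$ by at most $d\,2^{-r}$. Hence, for large $r$,
\begin{equation}\label{eq:N}
\|N_{r,d}^*F\|=\|N_{r,d}F\|\le(d+1)2^{-r}.
\end{equation}
The equality holds because $N_{r,d}$ is a linear combination of commuting unitaries, and so is normal.

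Let $d\ge1$ and $AW=W^{\otimes d}A$. For elementary $F\in\cH$ and $F'\in\cH^{\otimes d}$ we have
\[
\langle A\,rP_r(W)F,F'\rangle=\langle AF,rP_r(W^{\otimes d})^*F'\rangle.
\]
Let $r\to\infty$ with $t_r=t$ fixed. By \eqref{eq:N} the left side tends to $\langle AV_tF,F'\rangle$. The right side tends to $0$ if $d\ge2$, and to $\langle V_tAF,F'\rangle$ if $d=1$. This proves \eqref{s2}. It also proves \eqref{s3}, because $1$ and $\sqrt2$ generate a dense subgroup of $\R$.

For \eqref{s4}, note that $r^dP_r$ has $L^2$ norm $r^d2^{-r}$ with respect to normalized Lebesgue measure on the circle. So it tends to $0$ almost everywhere. Let $E$ be a Borel set on which this convergence is uniform, and let $\Pi_E$ be the corresponding spectral projection of $W^{\otimes d}$. This projection commutes with $V_t^{\otimes d}$. For elementary $F$, \eqref{eq:N} gives
\[
\|\Pi_EF\|=\lim_{r\to\infty}\|r^dP_r(W^{\otimes d})\Pi_EF\|=0.
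\]
By Egorov's theorem, countably many such sets $E$ cover a set of full Lebesgue measure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mixing}]
First let $h=0$, and put $M_\cT=(Z_1\times D_\cT)_*$. By \ref{P1}, this depends continuously on $\cT$. It is mixing by Lemma~\ref{lem:spectral}\eqref{s1}. It has singular spectrum by Lemma~\ref{lem:spectral}\eqref{s4}, and therefore zero entropy. If $\cT$ is illfounded, then $D_\cT=S_1$ for a flow $(S_t)$, and $M_\cT$ is the time-one map of the flow $((Z_t\times S_t)_*)$.

Suppose that $Q^p=M_\cT$ with $p\ge2$. By Lemma~\ref{lem:root} it is enough to find a $p$-th root of $D_\cT$. The Koopman operators of $Q$ and $Q^{-1}$ preserve integrals and commute with that of $M_\cT$. By \ref{P1} and Lemma~\ref{lem:spectral}\eqref{s2}, they preserve the summand $\cH$. So there is a unitary $A$ on $\cH$ with
\[
I(\varphi)\circ Q=I(A\varphi)\quad(\varphi\in\cH),\qquad A^p=W.
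\]

Let $\varphi$ be the indicator of a set of finite measure. Then $I(A\varphi)$ and $I(\varphi)$ have the same law. By \ref{P2} and uniqueness of the L\'evy measure, $A\varphi$ is the indicator of a set of the same measure. This applies to $A^{-1}$ as well. Being unitary, $A$ also preserves the measures of intersections. It thus defines an automorphism of the measure algebra, and so it is the Koopman operator of an automorphism $Q_0$ of $\Omega\times Y$ with $Q_0^p=Z_1\times D_\cT$.

By Lemma~\ref{lem:spectral}\eqref{s3}, $Q_0$ commutes with the flow $(Z_t\times\id)$. Since $(Z_t)$ is ergodic, the invariant sets of this flow are the sets $\Omega\times E$ with $E\subseteq Y$, up to null sets. Hence $Q_0$ induces a nonsingular automorphism $Q_1$ of $(Y,\nu)$ with $Q_1^p=D_\cT$. The probability measure $\nu\circ Q_1$ is $D_\cT$-invariant and equivalent to $\nu$. As $D_\cT$ is ergodic, it equals $\nu$. So $D_\cT\in\Root_p$, as required.

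For $h>0$ replace $M_\cT$ by $M_\cT\times B$, where $B$ is a Bernoulli shift of entropy $h$. This product is mixing and has entropy $h$. The shift $B$ embeds in a flow \cite{OrnFlow} (for $h=\infty$, take a countable product), so the product embeds in a flow when $\cT$ is illfounded. Its Pinsker factor is $M_\cT$. Any root of the product preserves the Pinsker $\sigma$-algebra and so induces a root of $M_\cT$.
\end{proof}

The examples just obtained all have a nontrivial factor of zero entropy, which leaves the following case open.

\begin{ques*}
Is the set of $K$-automorphisms that have a square root complete analytic?
\end{ques*}

\section{Complexity of $\Flow$ for discrete spectrum}\label{sec:ds}

An ergodic transformation with discrete spectrum is determined by its group of eigenvalues, and the existence of roots can be read off from the torsion of this group. Lamperti gave an example of such a transformation that has roots of all orders but lies in no flow (see \cite{KP}). We show that such examples cannot be recognized in a Borel way.

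\begin{thm}\label{thm:discrete}
There is a Borel map $\cT\mapsto E_\cT$ from $\Tr$ to the ergodic transformations with discrete spectrum such that $E_\cT\in\Root_\infty$ for all $\cT$, while $E_\cT\in\Flow$ if and only if $\cT$ is illfounded. The set of ergodic transformations with discrete spectrum that embed in a flow is complete analytic.
\end{thm}

We recall the classical criterion for embeddability, with its short proof.

\begin{fact}\label{fact:split}
Let $T$ be ergodic with discrete spectrum, and let $A$ be the group of all $x\in\R$ such that $e(x)$ is an eigenvalue of $T$. Then $T\in\Flow$ if and only if there is a homomorphism $m\colon A\to\Z$ with $m(1)=1$.
\end{fact}

\begin{proof}
A flow through $T$ preserves the one-dimensional eigenspace of $e(x)$, and acts on it by $e(t\xi(x))$ for some real $\xi(x)$. Multiplying eigenfunctions shows that $\xi$ is additive. Also $\xi(1)=0$ and $x-\xi(x)\in\Z$, so $m(x)=x-\xi(x)$ works. Conversely, $T$ is isomorphic to the translation of the dual group of $A/\Z$ by the character $x\mapsto e(x)$. Given $m$, the translations by the characters $x\mapsto e(t(x-m(x)))$ form a flow through it.
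\end{proof}

We now code trees by divisibility in a torsion-free group. Codings of this general kind were used for other problems in \cite{DM,Riggs}.

\begin{proof}[Proof of Theorem~\ref{thm:discrete}]
Let $\mathcal U$ be the set of finite sequences $u=((k_1,i_1),\dots,(k_d,i_d))$ of pairs of integers with $0\le i_l<k_l$ for each $l$. Write $|u|=d$ and $\bar u=(i_1,\dots,i_d)$. Fix distinct odd primes $p_0,p_1,\dots$, and real numbers $x_u$, $u\in\mathcal U$, which together with $1$ are linearly independent over $\Q$. Let $A_\cT\subseteq\R$ be the group generated by $1$, all the $x_u$, the number $(x_\emptyset-1)/2$, and the numbers
\begin{equation}\label{eq:gens}
p_{|u|}^{-k}\Bigl(x_u-\sum_{i<k,\ \bar u\cat i\in\cT}x_{u\cat(k,i)}\Bigr)\qquad(u\in\mathcal U,\ k\ge1).
\end{equation}
List these generators in a fixed order as $g_0,g_1,\dots$. Each is a locally constant function of $\cT$. Let $E_\cT$ be the translation by $g=(g_n)$ on the closed subgroup of $\T^\omega$ generated by $g$, with its Haar measure $\nu_\cT$. It is ergodic, with discrete spectrum and eigenvalue group $e(A_\cT)$.

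The measure $\nu_\cT$ is nonatomic, since $A_\cT/\Z$ is infinite. Its Fourier coefficient at $(l_n)$ is $1$ if $\sum_nl_ng_n\in\Z$ and $0$ otherwise, so $\nu_\cT$ depends continuously on $\cT$. Compose a fixed Borel bijection $\T^\omega\to[0,1]$ with the distribution function of the image of $\nu_\cT$. This carries $\nu_\cT$ to Lebesgue measure and makes $\cT\mapsto E_\cT$ a Borel map into $\Aut$.

Suppose that an integer combination of the generators is rational, and let $l$ be the coefficient of $(x_\emptyset-1)/2$ in it. The total coefficient of $x_\emptyset$ is zero, and it is the sum of $l/2$ and a fraction with odd denominator. So $l$ is even and the combination is an integer. Thus $A_\cT/\Z$ is torsion-free, its dual group is divisible, and $E_\cT\in\Root_\infty$.

It remains to compare the criterion of Fact~\ref{fact:split} with the existence of a branch. Suppose that $m\colon A_\cT\to\Z$ is a homomorphism with $m(1)=1$. Then $m(x_\emptyset)$ is odd, hence nonzero. If $m(x_u)\ne0$, choose $k$ such that $p_{|u|}^k$ does not divide $m(x_u)$. By \eqref{eq:gens} there is $i<k$ with $\bar u\cat i\in\cT$ and $m(x_{u\cat(k,i)})\ne0$. Iterating this gives a branch of $\cT$.

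Conversely, let $z\in\omega^\omega$ be a branch. Put $m(1)=1$, and put $m(x_u)=0$ unless $\bar u$ is an initial segment of $z$. On the remaining $u$ we define integers $m(x_u)$ by induction on $d=|u|$, so that $p_d^{z(d)}$ divides $m(x_u)$. Start with $m(x_\emptyset)=p_0^{z(0)}$. Given $m(x_u)$ and $k>z(d)$, let $u'=u\cat(k,z(d))$, and use the Chinese remainder theorem to choose
\[
m(x_{u'})\equiv m(x_u)\pmod{p_d^k},\qquad m(x_{u'})\equiv0\pmod{p_{d+1}^{z(d+1)}}.
\]
Extend $m$ linearly over $\Q$. Its value at $(x_\emptyset-1)/2$ is an integer because $p_0$ is odd. Its value at \eqref{eq:gens} is zero if $\bar u$ is not an initial segment of $z$. Otherwise that value is an integer: by the first congruence if $k>z(d)$, and because $p_d^k$ divides $m(x_u)$ if $k\le z(d)$. So $m$ maps $A_\cT$ into $\Z$, and $E_\cT\in\Flow$.

The last assertion of the theorem follows from a result of Kechris \cite{Kechris97}: an analytic set to which a complete analytic set reduces by a Borel map is itself complete analytic.
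\end{proof}

\end{document}
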